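\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\EE{\mathbb E}\def\P{\mathbb P}
\def\E{\mathscr E}\def\D{\mathscr D}\def\F{\mathscr F}\def\T{\mathscr T}
\def\Sc{\mathscr S}\def\Hc{\mathscr H}\def\G{\mathscr G}
\def\dd{\,{\rm d}}\def\vv{\varepsilon}
\def\Var{{\rm Var}}\def\Ric{{\rm Ric}}\def\diam{{\rm diam}\,}
\def\tM{\widetilde M}\def\tg{\tilde\gamma}

\title{\bf Reptation for Stochastic Heat Equations\\ with Values in a Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic heat equation for a string of length $L$ with free ends in a closed Riemannian manifold $M$, as constructed by R\"ockner, Wu, Zhu and Zhu from the $L^2$-Dirichlet form. We prove that its relaxation time is at most $CL^3$, with no assumption on the curvature.

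If $M$ carries some metric of negative curvature, this order is exact, and we identify the motion. On the time scale $L^3$ the string converges to the reptation process of de Gennes, Doi and Edwards, in which a Brownian path slides along itself and is renewed at its ends. The diffusivity of the centre of mass is asymptotic to a constant times $L^{-2}$.
\end{abstract}

\noindent Keywords: Stochastic heat equation; Dirichlet form; Poincar\'e inequality; Negative curvature; Reptation; Mosco convergence

\section{Introduction}

The stochastic heat equation with values in a Riemannian manifold $(M,g)$ describes an elastic string in a heat bath. Formally it reads
\begin{equation}\label{she}
{\rm d}X_t(s)=\tfrac12\nabla_s\partial_sX_t(s)\dd t+{\rm d}W_t(s),\qquad s\in[0,L],
\end{equation}
with a space-time white noise tangent to $M$. Funaki \cite{Fun} treated regular noise, and local solutions for white noise were obtained in \cite{Hai,BGHZ} by regularity structures. Our starting point is the work of R\"ockner, Wu, Zhu and Zhu \cite{RWZZ}. They realise \eqref{she} as a global diffusion, reversible for Wiener measure, by closing the Dirichlet form of the $L^2$-gradient on path space.

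A main theme of \cite{RWZZ} is the effect of geometry on the approach to equilibrium. For a string pinned at one end and $\Ric\ge-K$, they prove a log-Sobolev inequality, improving a constant of Gourcy and Wu \cite{GW}. For $K>0$ the constant grows exponentially in $L$. Chen, Wu, Zhu and Zhu \cite{CWZZ} showed that infinite strings are exponentially ergodic under strictly positive Ricci curvature and fail to be ergodic under negative sectional curvature. These results leave open how long a finite string in a negatively curved manifold needs to relax, and by what motion it does so.

Polymer physics suggests two possible answers.

\medskip
\noindent\textbf{A. Rouse motion.} On a flat torus, \eqref{she} is linear. Its cosine modes relax independently, the slowest at rate $\pi^2/(2L^2)$, and the centre of mass has diffusivity $1/L$.

\medskip
\noindent\textbf{B. Reptation.} De Gennes \cite{dG} predicted that a chain among fixed obstacles is confined to a tube, which it can leave only by sliding along it. The relaxation time should then be of order $L^3$ and the diffusivity of order $L^{-2}$. Doi and Edwards \cite{DE} built the theory of entangled polymers on this picture.

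\medskip
The statistics of the tube are known to be governed by hyperbolic geometry \cite{KN}. For the dynamics there are rigorous bounds in the repton model \cite{Rub,PS}, where motion along the tube is built into the rules. To our knowledge, reptation has not been derived from a Langevin equation for the chain. We derive it from \eqref{she}, with the topology of $M$ in the role of the obstacles.

In the first part of the paper we prove that, on every closed manifold, the string with free ends satisfies
$$\Var(F)\le CL^3\,\E_L(F,F),\qquad L\ge1$$
(Theorem \ref{T1}). The proof shifts the string by passing a piece of slack through it, in the spirit of de Gennes' defects and of the moving particle lemma \cite{KL}. The obstacle is that Brownian bridges need not have a spectral gap, as Eberle \cite{Eb} showed for the Ornstein--Uhlenbeck form. We therefore resample only small pieces of the path, delimited by forward and backward stopping times.

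In the second part we assume that $M$ carries some negatively curved metric, which need not be $g$. This covers every metric on a closed orientable surface of genus at least two. We show that the shape of the string converges, on the time scale $L^3$, to the Doi--Edwards process (Theorem \ref{T2}). Consequently the spectral gap has exact order $L^{-3}$. We also find the exact asymptotics of the diffusivity, and show that pinning one end makes the gap exponentially small (Theorem \ref{T3}). Thus the exponential constant of \cite{GW,RWZZ} is unavoidable for pinned strings, while for free strings it is far from the truth.

The tube is the geodesic shadowed by the lifted string. The mobility along it is given by a variational formula of Varadhan's non-gradient type \cite{Var}. As in the subadditive approach to homogenisation (see \cite{GGM}), an average of local near-minimisers is almost harmonic at the macroscopic scale. Tartar's method of oscillating test functions then gives Mosco convergence, with no need to classify closed forms. The first part is what makes the mobility positive.

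Our limit theorem concerns finite-dimensional distributions in equilibrium. We work throughout with the diffusion of \cite{RWZZ} and do not compare it with the solutions of \cite{BGHZ}.

Section 2 fixes the Dirichlet form. Section 3 proves the Poincar\'e inequality. Section 4 constructs the tube and the mobility and proves the limit theorems. Two technical lemmas are proved in the appendix.

\section{Dirichlet form on free path space}

Let $(M,g)$ be closed and connected, of dimension $d$, with distance $\rho$. Let $p_t$ be the heat kernel of $\frac12\Delta$ with respect to the normalised volume. We write $\P$ for the law of stationary Brownian motion $(\gamma_s)_{s\in\R}$, $\EE$ for its expectation and $\|\cdot\|_2$ for the norm of $L^2(\P)$. The law $\P$ is invariant under time reversal and under the shifts $\theta_a\gamma=\gamma(\cdot+a)$. It is mixing, since $p_t\to1$ uniformly. Let $\mu_L$ be the law of $\gamma|_{[0,L]}$, for $L\ge1$.

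As in \cite{RWZZ}, $\F C_b^1$ consists of the functions
$$F(\gamma)=f\Big(\int_0^Lg_1(s,\gamma_s)\dd s,\dots,\int_0^Lg_n(s,\gamma_s)\dd s\Big),$$
with $f\in C_b^1(\R^n)$ and $g_i\in C^{0,1}([0,L]\times M)$. The gradient is $DF(s)=\sum_i\partial_if\,\nabla g_i(s,\gamma_s)$, extended by zero outside $[0,L]$. Put
$$\|DF\|_I^2=\int_I|DF(s)|^2\dd s,\qquad \|DF\|=\|DF\|_{\R},\qquad \|DF\|_2^2=\EE\|DF\|^2 .$$
By \cite[Section 2.3]{RWZZ}, the form $\E_L(F,F)=\frac12\|DF\|_2^2$ is closable in $L^2(\mu_L)$, and its closure $(\E_L,\D(\E_L))$ is a quasi-regular Dirichlet form. We denote by $X^L$ the associated diffusion started from $\mu_L$, and by
$$\lambda(L)=\inf\{\E_L(F,F):F\in\D(\E_L),\ \Var(F)=1\}$$
its spectral gap. Using Brownian motion started at a point $o$ gives the pinned form of \cite[Section 2.1]{RWZZ}, with gap $\lambda^o(L)$.

In Section 4 we need functions of a lift $\tg$ of $\gamma$ to the universal cover $\tM$, with deck group $\Gamma$. There $\tM$ is diffeomorphic to $\R^d$, so the bounded Borel paths $\eta:[0,L]\to\tM$ form a Banach space under the supremum norm. A function $F$ on this space is called \emph{regular} if it is $C^1$ with derivative $v\mapsto\int_0^L\langle DF(\eta)(s),v(s)\rangle_g\dd s$, where $\eta\mapsto DF(\eta)$ is continuous into $L^2([0,L])$ and $\|DF\|$ is bounded. Elements of $\F C_b^1$ are regular.

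\begin{lem}\label{Ldom}
If $F$ is regular and $\Gamma$-invariant and $F(\tg)\in L^2(\mu_L)$, then $F(\tg)\in\D(\E_L)$, with gradient $DF$. For the pinned form the same holds without invariance, if $\tg$ starts at a fixed lift of $o$.
\end{lem}

The proof is in the appendix. Constants $c,C>0$ may change from line to line and never depend on $L$.

\section{Poincar\'e inequality for free strings}

\begin{thm}\label{T1}
For every closed connected Riemannian manifold there is $C$ such that
$$\Var(F)\le CL^3\,\E_L(F,F),\qquad L\ge1,\ F\in\D(\E_L).$$
\end{thm}

\begin{Remark}
The exponent $3$ is optimal, and no polynomial bound holds for pinned strings; see Theorem \ref{T3}.
\end{Remark}

The theorem follows from a bound on the cost of a unit shift.

\begin{prp}\label{Pshift}
For $L\ge1$ and $F\in\F C_b^1$ we have $\|F\circ\theta_1-F\|_2^2\le CL\|DF\|_2^2$.
\end{prp}

\noindent\textbf{Proof of Theorem \ref{T1}.} Let $F\in\F C_b^1$ be centred. Choose an integer $n_0$ with $|p_t-1|\le\frac12$ for $t\ge n_0$, and put $n=\lceil L\rceil+n_0$. The Markov property gives $|\EE[F\cdot F\circ\theta_n]|\le\frac12\|F\|_2^2$. Hence
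$$\|F\|_2^2\le\|F\circ\theta_n-F\|_2^2\le n^2\|F\circ\theta_1-F\|_2^2\le CL^3\|DF\|_2^2 .\eqno\square$$

\subsection{Confined bridges}

Fix $R>0$ so small that, for each $y$, the ball $B(y,3R)$ is strongly convex and $\rho(y,\cdot)^2$ is smooth and convex on it. The next lemma combines the semi-classical bridge of Elworthy and Truman \cite{ET} with the observation of \cite{GW} that the $L^2$-gradient needs only lower curvature bounds.

\begin{lem}\label{Lbridge}
Fix $T_0>0$. For $y\in M$ and $\tau\in\R$ there is a time-inhomogeneous diffusion in $B(y,2R)$, on the time interval $[\tau-T_0,\tau]$, with the following properties. Let $\nu$ be its law started at $x\in B(y,R)$ at time $s_0$, and let $\beta$ be the Brownian bridge from $(s_0,x)$ to $(\tau,y)$. Then, with $C=C(M,g,T_0)$:
\begin{enumerate}
\item[(i)] $\nu\le C\beta$.
\item[(ii)] If $S\le\tau$ is a stopping time, then $\beta\le C\nu$ on $\F_S\cap\{\gamma([s_0,S])\subset B(y,R)\}$.
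\item[(iii)] Let $F\in\F C_b^1$, with the path outside $[s_0,\tau]$ frozen. The martingale $\nu[F|\F_s]$ has quadratic variation $\int|H_s|^2\dd s$, where $|H_s|\le C\nu[\|DF\|_{[s,\tau]}\,|\,\F_s]$.
\item[(iv)] $\nu\big[|F-\nu[F]|\big]\le C\beta\big[\|DF\|_{[s_0,\tau]}^{3/2}\big]^{2/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $r=\rho(y,\cdot)$, and let $J$ be the Jacobian of $\exp_y$, viewed as a function on the ball. Put
$$U=u(r),\quad u(r)=\frac{(r-R)_+^4}{2R-r},\qquad\psi_t=t^{-d/2}J^{-1/2}e^{-r^2/2t-U}.$$
Our diffusion has generator $\frac12\Delta+\nabla\log\psi_{\tau-s}$. It does not reach $\{r=2R\}$, because $u'$ is of order $(2R-r)^{-2}$ there. The usual parametrix computation gives
$$V:=\frac{\frac12\Delta\psi-\partial_t\psi}{\psi}=\tfrac12J^{1/2}\Delta J^{-1/2}+\tfrac12|\nabla U|^2-\tfrac12\Delta U+u'(r)\Big(\frac rt+\tfrac12\partial_r\log J\Big).$$
So $V\ge-C$ on $B(y,2R)$ and $|V|\le C$ on $B(y,R)$. By Girsanov's theorem, on $\F_s$ with $s<\tau$,
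$$\frac{{\rm d}\nu}{{\rm d}\beta}=\frac{\psi_{\tau-s}(\gamma_s)}{p_{\tau-s}(\gamma_s,y)}\,\frac{p_{\tau-s_0}(x,y)}{\psi_{\tau-s_0}(x)}\,e^{-\int_{s_0}^sV}\,1_{\{\gamma([s_0,s])\subset B(y,2R)\}} .$$
The heat kernel asymptotics off the cut locus \cite[Chapter 5]{Hsu} show that $\psi_t/p_t(\cdot,y)$ is comparable to $e^{-U}$ on $B(y,2R)$, uniformly in $y$ and $t\le T_0$. The density is therefore a bounded martingale, and it is bounded below as long as the path stays in $B(y,R)$. This gives (i) and (ii).

Since $r^2$ and $U$ are convex, the Hessian of $-\log\psi$ is bounded below, as is $\Ric$. Under the parallel coupling (see \cite{Wang}), the distance between two copies of the diffusion therefore grows by at most a constant factor. Let first $F=f(\gamma_{t_1},\dots,\gamma_{t_n})$ with $f\in C^1$ and $t_i<\tau$. Between the times $t_i$, $\nu[F|\F_s]$ is a classical solution of the backward equation in $(s,\gamma_s)$, and $H_s$ is its gradient. The coupling gives $|H_s|\le C\nu[\sum_{t_i>s}|\nabla_if|\,|\,\F_s]$. Approximating $F\in\F C_b^1$ by Riemann sums and using Cauchy--Schwarz gives (iii).

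Finally, by the Burkholder--Davis--Gundy inequality and (iii), the left side of (iv) is at most $C\nu[\sup_s\nu[\|DF\|_{[s_0,\tau]}|\F_s]]$. Doob's inequality in $L^{3/2}$ and (i) complete the proof.
\end{proof}

\subsection{Moving a defect}

\noindent\textbf{Proof of Proposition \ref{Pshift}.}
\textbf{(a) A chain of intervals.} Embed $M$ smoothly in $\R^{m-1}$ and fix $r>0$. A \emph{crossing} is either an interval $[n,n+1]$, $n\in\Z$, or a time interval on which one coordinate of $\gamma$ travels from a level in $r\Z$ to an adjacent level, staying strictly between them in the interior. There are $m$ types of crossings, and those of one type have disjoint interiors. Let $N(I)$ be the number of crossings contained in $I$. If $N(I)\le2m$, then $|I|\le C_0:=2m+2$ and, for $r$ small enough, $\diam\gamma(I)\le R/4$. We fix such an $r$.

Right ends of crossings are called \emph{forward marks}, and left ends \emph{backward marks}. Both sets are locally finite and contain $\Z$. Enumerate the forward marks as $-2=P_0<P_1<\cdots$, and the backward marks as $Q_0>Q_1>\cdots$ starting from $Q_0=\lceil L\rceil+C_0+2$. The $P_j$ are stopping times, and the $Q_k$ are stopping times for the reversed path.

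Consider intervals $[p,q]$ with $p$ a forward and $q$ a backward mark. Moving $p$ or $q$ to the next mark of its kind changes $N([p,q])$ by at most $m$. Start with $p=-2$ and the first $q$ for which $N([p,q])\ge1$, so that $q\le-1$. Then advance $p$ if $N([p,q])>m$, and advance $q$ otherwise. Stop when $p\ge L$. We obtain a finite chain of intervals with $1\le N\le2m$. Each contains a bounded number of marks, so each time is covered by a bounded number of them. Their total length is thus at most $CL$.

\textbf{(b) The defect.} For $p<q\le p+C_0$, let $\beta^{p,q}$ be the law, given $\gamma$, of the path that equals $\gamma$ on $(-\infty,p]$, equals $\gamma(\cdot-1)$ on $[q+1,\infty)$, and is a Brownian bridge in between. It depends on $\gamma$ only outside $(p,q)$. Set
$$e(p,q)^2=\beta^{p,q}\Big[\|DF\|_{[p,q+1]}^2\big(1+N([p,q+1])\big)^{-3}\Big].$$
Each half of a bridge of duration in $[1,C_0+1]$ has a bounded density with respect to Brownian motion started at the corresponding end. So $N([p,q+1])$ has bounded moments under $\beta^{p,q}$, and H\"older's inequality gives
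\begin{equation}\label{hold}
\beta^{p,q}\big[\|DF\|_{[p,q+1]}^{3/2}\big]^{2/3}\le Ce(p,q).
\end{equation}

Suppose also that $\rho(\gamma_p,\gamma_q)\le R/4$. Let $f(p,q)$ be the mean of $F$ under $\beta^{p,q}$ conditioned on the bridge having diameter less than $R/2$. This event has probability at least $c$. Let $f^\nu(p,q)$ be the mean of $F$ when the bridge is replaced by the diffusion of Lemma \ref{Lbridge}, with $y=\gamma_q$ and $\tau=q+1$. By parts (ii) and (iv) of that lemma and \eqref{hold},
\begin{equation}\label{ffnu}
|f(p,q)-f^\nu(p,q)|\le Ce(p,q).
\end{equation}

On the first interval of the chain $f=F\circ\theta_{-1}$, and on the last $f=F$. For each step let $\delta f$ be the increment of $f$, and let $I$ be the shorter of the two intervals. By Cauchy--Schwarz,
$$|F-F\circ\theta_{-1}|^2\le CL\sum_{\rm steps}|I|^{-1}|\delta f|^2 .$$
It remains to bound the expectation of the sum by $C\|DF\|_2^2$. Time reversal, combined with a unit shift of $F$, exchanges the roles of $p$ and $q$ in the definitions of the marks and of $f$. So it suffices to treat the steps in which $p$ moves.

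\textbf{(c) A change of measure.} Fix $k$ and write $Q=Q_k$. Let $S$ be a forward mark $P_j$, and let $\Psi\ge0$ be a function of the \emph{outer data}, that is, of the past $(S,\gamma|_{(-\infty,S]})$ and the future $(Q,\gamma|_{[Q,\infty)})$. Let $\EE'$ denote expectation when the past is read from a stationary Brownian motion $\gamma'$ and the future from $\gamma'(\cdot+1)$. We claim that
\begin{equation}\label{transfer}
\EE\big[(Q-S)^{-1}\Psi;\ S<Q,\ N([S,Q])\ge1\big]\le C\,\EE'[\Psi;\ S<Q].
\end{equation}
The future has the same law on both sides. Condition on it, and write $q=Q$, $y=\gamma_Q$. By the strong Markov property of the reversed path, the remainder is a Brownian motion run backwards from $y$, from time $q$ on the left and from time $q+1$ on the right. On $\F_S\cap\{S<q\}$ these laws have densities $p_{q-S}(\gamma_S,y)$ and $p_{q+1-S}(\gamma_S,y)\ge c$ with respect to $\P$. Given $\F_S$, the rest is a bridge in both cases. In particular, under $\EE'$ and given the outer data, $\gamma'$ has law $\beta^{S,Q}$.

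A crossing in $[S,q]$ requires $t:=q-S\ge1$ or a diameter at least $c$. For $t\ge1$, $t^{-1}p_t$ is bounded. For $t<1$, splitting the bridge at its midpoint shows that $p_t(x,y)$ times the bridge probability of such a diameter is at most $Ct^{-d/2}e^{-c/t}\le Ct$. This proves \eqref{transfer}.

\textbf{(d) Summation.} Consider a step from $[P_j,Q]$ to $[P_{j+1},Q]$. It can occur only on the event
$$A_j=\big\{P_{j+1}<Q\le P_j+C_0,\ \ \gamma_{P_j},\gamma_{P_{j+1}}\in\overline B(\gamma_Q,R/4)\big\}.$$
Apply \eqref{transfer} with $S=P_{j+1}$ and $\Psi=1_{A_j}|\delta f|^2$. By \eqref{ffnu}, the expected contribution of this step is at most
$$C\,\EE'\Big[e(P_j,Q)^2+e(P_{j+1},Q)^2+|f^\nu(P_{j+1},Q)-f^\nu(P_j,Q)|^2;\ A_j\Big].$$
For the last term, condition on the outer data at $(P_j,Q)$. Since $N([P_j,P_{j+1}])\le m$, the path stays in $B(\gamma_Q,R/2)$ up to time $P_{j+1}$. By Lemma \ref{Lbridge}(ii) we may replace the bridge by $\nu$, under which $f^\nu(\cdot,Q)$ is the martingale of part (iii). Parts (iii) and (i) and \eqref{hold} give $|H_s|\le Ce(s,Q)$. Using the It\^o isometry and returning to the bridge by (i), the last term contributes at most
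$$C\,\EE'\Big[\int_{P_j}^{P_{j+1}\wedge Q}e(s,Q)^2\dd s;\ P_j<Q\le P_j+C_0\Big].$$

Now sum over $j$ and $k$. Under $\EE'$, each $e^2$ is a conditional expectation of a function of $\gamma'$, and $Q+1$ is a backward mark of $\gamma'$. The total is therefore at most
$$C\,\EE\sum_{q}\Big(\sum_{p}\frac{\|DF\|^2_{[p,q]}}{(1+N([p,q]))^3}+\int\frac{\|DF\|^2_{[s,q]}}{(1+N([s,q]))^3}\dd s\Big).$$
Here $q$ runs over backward marks and $p$ over forward marks, and all intervals have length in $[1,C_0+1]$. Such an interval contains an integer $n$. If $p$ is the $i$-th forward mark to the left of $n$ and $q$ is the $i'$-th backward mark to its right, then $1+N([p,q])\ge c(i+i')$. Likewise $1+N([s,q])\ge ci'$. Since $\sum_{i,i'\ge1}(i+i')^{-3}<\infty$, the total is at most $C\sum_n\EE\|DF\|_{[n-C,n+C]}^2\le C\|DF\|_2^2$. \hfill$\square$

\section{Reptation}

From now on we assume:
\begin{quote}
\textbf{(N)} $M$ carries a Riemannian metric $g_0$ with sectional curvature at most $-1$.
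\end{quote}
Brownian motion and gradients still refer to $g$. Geodesics, and the distance $d_0$ on $\tM$, refer to $g_0$.

\subsection{The limiting process}

Let $\omega$ be a smooth $\R^k$-valued one-form on $M$. For $x,y\in\tM$, let $w(x,y)$ be the integral of its lift along the geodesic from $x$ to $y$. Geodesic triangles can be filled with bounded area, so by Stokes' theorem (cf.\ \cite{BG})
\begin{equation}\label{quasi}
|w(x,z)-w(x,y)-w(y,z)|\le C,\qquad|w(x,y)|\le Cd_0(x,y).
\end{equation}
We call $\omega$ \emph{nondegenerate} if no nonzero linear combination of its components has zero integral along every closed geodesic. Such forms exist: take $k=1$ and a form supported near a short arc of a closed geodesic. The rescaled \emph{shape} of a string is
$$Y^L(\gamma)(x)=L^{-1/2}\,w(\tg_0,\tg_{xL}),\qquad x\in[0,1].$$
For two-sided paths we use the same formula for all $x\in\R$. If $\omega$ is closed, $Y^L$ is just the rescaled line integral of $\omega$ along the string.

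The \emph{reptation process} with mobility $\chi>0$ and covariance $\Sigma$ is the following stationary Markov process $(Y_t)$ in $C([0,1],\R^k)$. The path $Y_0$ is a Brownian motion with covariance $\Sigma$. Let $B$ be an independent real Brownian motion with variance $\chi$, and let
$$J_t=\Big[\max_{[0,t]}B,\ 1+\min_{[0,t]}B\Big]$$
be the surviving part of the tube, which may be empty. The increments of $Y_t$ on $J_t-B_t$ are those of $Y_0$ on $J_t$. On the rest of $[0,1]$ they are independent Brownian increments, and $Y_t(0)=0$.

\begin{thm}\label{T2}
Assume {\rm(N)}. There is $\chi\in(0,\infty)$ with the following property. For every nondegenerate $\omega$ there is a positive definite $\Sigma$ such that, as $L\to\infty$, the $C([0,1],\R^k)$-valued process
$$\big(Y^L(X^L_{L^3t})\big)_{t\ge0}$$
converges in finite-dimensional distributions to the reptation process with mobility $\chi$ and covariance $\Sigma$.
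\end{thm}

Suppose that $\omega$ is real, closed and not exact. Then it is nondegenerate. Let $h$ be a primitive on $\tM$, and let $Z=L^{-1}\int_0^Lh(\tg_s)\dd s$ be the centre of mass in the direction $\omega$. Its gradient does not depend on the lift. We define its diffusivity by the usual variational formula for reversible processes \cite{DFGW}:
$$\mathbf D(L)=\inf_{F\in\D(\E_L)}\|DZ+DF\|_2^2 .$$

\begin{thm}\label{T3}
Assume {\rm(N)}. Then:
\begin{enumerate}
\item[(i)] $0<\liminf_{L\to\infty}L^3\lambda(L)\le\limsup_{L\to\infty}L^3\lambda(L)\le\pi^2\chi/2$.
\item[(ii)] If $\omega$ is real, closed and not exact, then $\lim_{L\to\infty}L^2\mathbf D(L)=\chi\Sigma$.
\item[(iii)] For the pinned string, $\lambda^o(L)\le Ce^{-cL}$.
\end{enumerate}
\end{thm}

\begin{Remark}
(i) Let $M$ be a closed surface of genus at least two in the flat torus $\R^3/\Z^3$, with coordinate forms ${\rm d}x_1,{\rm d}x_2,{\rm d}x_3$ independent in $H^1(M,\R)$. Then $Y^L$ is the actual shape in $\R^3$ of a string moving on a triply periodic surface.

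(ii) The variables $Y^L(1)$ have bounded moments by Lemma \ref{Lclt}. So Theorem \ref{T2} and \eqref{chaos} below show that the end-to-end vector has limiting autocorrelation
$$\Sigma\sum_{n\ {\rm odd}}\frac8{\pi^2n^2}\,e^{-\pi^2n^2\chi t/2}.$$
This is the tube survival function of \cite{dG,DE}. Theorem \ref{T3}(ii) is the relation in \cite{DE} between diffusivity, relaxation time and coil size.

(iii) We do not determine whether $L^3\lambda(L)$ converges. Rare tubes could make the gap smaller than the rate seen by typical strings.
\end{Remark}

\subsection{The tube}

Write $(y|z)_x=\frac12(d_0(x,y)+d_0(x,z)-d_0(y,z))$ for the Gromov product, extended to the boundary $\partial\tM$. Estimates of the following kind are standard; the appendix contains a proof.

\begin{lem}\label{Lhyp}
Brownian motion on $\tM$ converges almost surely to a point $\tg_\infty\in\partial\tM$. For all $x,y\in\tM$, $z\in\tM\cup\partial\tM$ and $r\ge0$,
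$$\P_x\big(d_0(y,\tg_t)\le ct\big)\le Ce^{-ct}\quad(t<\infty),\qquad\P_x\big((z|\tg_t)_x\ge r\big)\le Ce^{-cr}\quad(t\le\infty).$$
\end{lem}

A lift of the two-sided path thus has distinct ends $\xi=(\xi_-,\xi_+)$. Let $\mathbf c$ be the unit speed geodesic from $\xi_-$ to $\xi_+$, and let $b$ be the Busemann function at $\xi_-$, normalised by $b(\mathbf c(r))=r$. It is $C^1$ and $1$-Lipschitz for $d_0$. Nothing below depends on the choice of origin on $\mathbf c$. We have
\begin{equation}\label{buse}
b(y)-b(x)=d_0(x,y)-2(\xi_-|y)_x,\qquad d_0\big(x,\mathbf c(b(x))\big)\le2d_0(x,\mathbf c)\le2(\xi_-|\xi_+)_x+C .
\end{equation}
Put $\ell=\EE[b(\tg_1)-b(\tg_0)]$. The next lemma is close to the central limit theorems of \cite{Led,BjH}.

\begin{lem}\label{Lclt}
We have $\ell>0$. For $p<\infty$ and $T\ge1$,
$$\Big\|\sup_{|t|\le T}\big(|b(\tg_t)-b(\tg_0)-\ell t|+|w(\tg_0,\tg_t)|\big)\Big\|_{L^p}\le C_p\sqrt T .$$
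Moreover, $Y^L$ converges in law, locally uniformly on $\R$, to a two-sided Brownian motion $Y$. Its covariance $\Sigma$ is positive definite if $\omega$ is nondegenerate.
\end{lem}

\begin{proof}
Asymptotic geodesics approach each other exponentially fast, so $w(z,y)-w(z,x)$ has a limit $w^-(x,y)$ as $z\to\xi_-$. It is additive, and $|w^--w|\le C$. Thus
$$S_t=\big(b(\tg_t)-b(\tg_0)-\ell t,\ w^-(\tg_0,\tg_t)\big)$$
is an additive functional, adapted to the filtration $\F_t=\sigma(\gamma_s,s\le t)$.

For $u=d_0$ or $u=w$, the function $u_n(x)=\EE_xu(x,\tg_n)$ descends to $M$, and it satisfies $|u_{n+1}-e^{\Delta/2}u_n|\le C$. Since $p_1\ge c$, the operator $e^{\Delta/2}$ strictly contracts oscillations. So the oscillation of $u_n$ is bounded uniformly in $n$. By \eqref{buse} and Lemma \ref{Lhyp}, it follows that $|\EE[S_n|\F_0]-\EE S_n|\le C$. Reversibility gives $\EE w(\tg_0,\tg_n)=0$, and $\EE S_n=n\EE S_1$, so $\EE S_n=0$. Also $\ell n=\EE d_0(\tg_0,\tg_n)+O(1)$, so $\ell>0$.

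We now use Gordin's method \cite{Gor}. If $v$ is a weak-$*$ limit point in $L^\infty$ of the Ces\`aro means of $\EE[S_n|\F_0]$, then $S_n+v\circ\theta_n-v$ is a martingale with stationary ergodic increments having all moments. Burkholder's inequality and the martingale invariance principle give the bound and the convergence. Non-integer times are controlled by the Gaussian tails of $\diam\tg([n,n+1])$, and negative times by stationarity.

For positivity we may take $k=1$. Given $\gamma_0,\dots,\gamma_n\in M$, the $n$ unit pieces of the path are independent bridges. By \eqref{quasi}, the conditional expectation of $w(\tg_0,\tg_n)$ given also the $j$-th piece equals $w(\tg_j,\tg_{j+1})$ plus a function of the endpoints $\gamma_0,\dots,\gamma_n$, up to a bounded error. A bridge can wind any number of times, in either direction, around a closed geodesic with nonzero integral. So this conditional expectation has conditional variance at least a fixed positive function of $(\gamma_j,\gamma_{j+1})$. These $n$ projections are orthogonal once centred. Hence $\Var\,w(\tg_0,\tg_n)\ge cn$.
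\end{proof}

\subsection{The mobility}

Let $\T_L$ be the space of $\Gamma$-invariant Borel functions $G(\eta,\xi)$ of a path $\eta$ on $[0,L]$ and a pair $\xi$ of distinct boundary points, which are regular in $\eta$ with $\|DG\|$ bounded uniformly in $\xi$. The gradient acts on $\eta$ with $\xi$ frozen. We evaluate $G$ at $\tg|_{[0,L]}$ and the ends of $\tg$. With $b_L(\eta)=L^{-1}\int_0^Lb(\eta_s)\dd s$, define
\begin{equation}\label{kappa}
\kappa=\inf_{L\ge1}\ \inf_{G\in\T_L}\ L\,\|D(b_L+G)\|_2^2,\qquad\chi=\kappa/\ell^2 .
\end{equation}
Clearly $\kappa<\infty$, and $\chi$ does not depend on $\omega$.

Fix $\vv\in(0,\frac14)$. Below, constants called $C$ do not depend on $\vv$, while $O(\cdot)$ and $o(\cdot)$ refer to $L\to\infty$ at fixed $\vv$. Choose $l$ and $G_0\in\T_l$ with $l\|D(b_l+G_0)\|_2^2<\kappa+\vv$. By smooth truncation we may take $G_0$ bounded. For large $L$, let $\sigma$ be the average of the translates of $b_l+G_0$ to those blocks $[jl,(j+1)l]$ that lie in $[\vv L,(1-\vv)L]$. This is a corrected position of the string along the tube, and $\sigma-b_L\in\T_L$.

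The gradients of the translates have disjoint supports. So the random variables $L\|D\sigma\|^2$ are bounded uniformly in $L$, and the ergodic theorem gives
\begin{equation}\label{qv}
L\|D\sigma\|^2\to\kappa_\vv:=\frac{l\|D(b_l+G_0)\|_2^2}{1-2\vv}\quad\text{in }L^2,\qquad\kappa\le\kappa_\vv\le\kappa+C\vv .
\end{equation}
For every $K\in\T_L$ and $t\in\R$, \eqref{kappa} gives $L\|D\sigma+tDK\|_2^2\ge\kappa$. Optimising over $t$ shows that $\sigma$ is almost harmonic:
\begin{equation}\label{harm}
|\EE\langle D\sigma,DK\rangle|\le\big(C\vv+o(1)\big)^{1/2}L^{-1/2}\|DK\|_2,\qquad\text{uniformly in }K\in\T_L .
\end{equation}

The shape of the tube as seen from $\sigma$ is
$$\hat Y^L(x)=L^{-1/2}\,w\Big(\mathbf c\big(\sigma-\tfrac12\ell L\big),\ \mathbf c\big(\sigma+(x-\tfrac12)\ell L\big)\Big),\qquad x\in\R .$$
Let $\G_L$ be the event that, for all $|s|\le L^{5/4}$,
\begin{equation}\label{good}
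d_0\big(\tg_s,\mathbf c(b(\tg_s))\big)\le L^{1/4},\qquad\big|b(\tg_s)-\sigma-\ell(s-\tfrac12L)\big|\le L^{3/4}.
\end{equation}
By \eqref{buse} and Lemmas \ref{Lhyp} and \ref{Lclt}, $\P(\G_L^c)=O(L^{-p})$ for every $p$.

On $\G_L$, the continuous map $\phi(x)=\frac12+(b(\tg_{xL})-\sigma)/(\ell L)$ is within $O(L^{-1/4})$ of the identity on compact sets. By \eqref{quasi}, the increments of $Y^L$ and of $\hat Y^L\circ\phi$ differ by $O(L^{-1/4})$. Off $\G_L$ we still have $|\hat Y^L(x)|\le C|x|\sqrt L$. Since $Y^L$ is tight with bounded moments, we conclude that
\begin{equation}\label{hatY}
\sup_{|x|\le A}|\hat Y^L(x)-Y^L(x)|\to0\quad\text{in }L^p,\qquad A,p<\infty .
\end{equation}

Let $\Hc$ be the $L^2$-space of the Brownian motion $Y$, with inner product $(\cdot,\cdot)$ and norm $|\cdot|$. Let $\Hc_0$ be the subspace of functions of $Y|_{[0,1]}$. The shifts $U_a\Phi(Y)=\Phi(Y(\cdot+a)-Y(a))$ form a unitary group, with skew-adjoint generator $\partial$. Let $\Sc$ be the linear span of the functions
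$$\Phi=\int\zeta(a)U_a\Phi_0\dd a,$$
where $\zeta\in C_c^\infty(\R)$ and $\Phi_0$ is a bounded Lipschitz function of finitely many increments. The space $\Sc$ is dense and invariant under $U_a$ and $\partial$, so it is a core for $\partial$. For $\Phi\in\Sc$ put $\hat\Phi=\Phi(\hat Y^L)$. At fixed $\xi$ this is a smooth function of $\sigma$. Hence $\hat\Phi\in\T_L$ and
\begin{equation}\label{chain}
D\hat\Phi=(\ell L)^{-1}(\partial\Phi)(\hat Y^L)\,D\sigma .
\end{equation}

\begin{lem}\label{Ldivcurl}
Let $K_L\in\T_L$ satisfy $\limsup_L(\|K_L\|_2+L^{3/2}\|DK_L\|_2)\le A$, and let $\Psi\in\Sc$. Then
$$\limsup_{L\to\infty}\Big|L^2\,\EE\big[\hat\Psi\langle D\sigma,DK_L\rangle\big]+\frac{\kappa_\vv}\ell\,\EE\big[K_L\,(\partial\Psi)(Y^L)\big]\Big|\le C(A,\Psi)\,\vv^{1/4}.$$
\end{lem}

\begin{proof}
Let $K'$ be a smooth $1$-Lipschitz truncation of $K_L$, with $|K'|\le2\vv^{-1/4}$ and $K'=K_L$ where $|K_L|\le\vv^{-1/4}$. The complementary event has probability at most $(A^2+o(1))\vv^{1/2}$. By Cauchy--Schwarz and \eqref{qv}, replacing $K_L$ by $K'$ changes each of the two terms by at most $C\vv^{1/4}+o(1)$. By \eqref{chain},
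$$L^2\,\EE\langle D\sigma,D(\hat\Psi K')\rangle=L^2\,\EE\big[\hat\Psi\langle D\sigma,DK'\rangle\big]+\ell^{-1}\EE\big[K'(\partial\Psi)(\hat Y^L)\,L\|D\sigma\|^2\big].$$
We have $L^{3/2}\|D(\hat\Psi K')\|_2\le C\vv^{-1/4}+o(1)$, so the left side is at most $C\vv^{1/4}+o(1)$ in absolute value by \eqref{harm}. Now use \eqref{qv} and \eqref{hatY} in the last term.
\end{proof}

A finite string does not know $\xi$. The next lemma removes the dependence on it. Let $I_L=[\vv L,(1-\vv)L]$ and $I_L'=[\frac12\vv L,(1-\frac12\vv)L]$.

\begin{lem}\label{Lproj}
Let $G\in\T_L$ be bounded and depend on the path only on $I_L$. Put $v(G)=\|G-\EE[G\,|\,\gamma|_{I_L'}]\|_2^2$. There is a bounded regular invariant function $F$ of the path alone such that $\|F-G\|_2^2\le v(G)$ and
$$\|\mathbf V+DF\|_2^2\le\|\mathbf V+DG\|_2^2+8(\vv L)^{-2}v(G)$$
for every square integrable vector field $\mathbf V$ along $\gamma$ that is supported in $I_L$ and determined by $\gamma|_{I_L}$.
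\end{lem}

\begin{proof}
Let $\mathbf h_x$ be the law of $\tg_\infty$ under $\P_x$. It is invariant under the heat semigroup in $x$, so $x\mapsto\mathbf h_x$ is $C^1$ in total variation, with bounded derivative. For $s\in[0,\frac12\vv L]$ and $t\in[(1-\frac12\vv)L,L]$, put
$$F_{s,t}(\eta)=\iint G(\eta,\xi)\,\mathbf h_{\eta_s}({\rm d}\xi_-)\,\mathbf h_{\eta_t}({\rm d}\xi_+),\qquad\text{so that}\quad F_{s,t}(\tg)=\EE\big[G\,\big|\,\gamma|_{[s,t]}\big].$$
Let $F$ be the average of $F_{s,t}$ over $s$ and $t$. It is bounded, regular and invariant, and $\|F-G\|_2^2\le v(G)$.

On $I_L$, $\mathbf V+DF$ is an average of conditional expectations of $\mathbf V+DG$, and Jensen's inequality applies. On the right end zone, $DF(t)$ is $2/(\vv L)$ times the average over $s$ of the gradient of $F_{s,t}$ in $\eta_t$. The function $F_{s,t}$ is harmonic in $\eta_t$, so It\^o's formula gives
$$\EE\int_{(1-\vv/2)L}^L|\nabla_{\eta_t}F_{s,t}|^2\dd t=\|F_{s,L}-F_{s,(1-\vv/2)L}\|_2^2\le v(G).$$
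The left end zone is symmetric, and $DF=0$ elsewhere.
\end{proof}

To estimate $v(G)$, let $\gamma'$ agree with $\gamma$ on $I_L'$ and be conditionally independent of it elsewhere. Then $v(G)=\frac12\EE|G(\gamma)-G(\gamma')|^2$. Choose lifts that agree on $I_L'$, and mark the objects of $\gamma'$ by primes.

Suppose that both paths belong to $\G_L$. Then $\mathbf c$ and $\mathbf c'$ both pass within $L^{1/4}$ of the two endpoints of $\tg|_{I'_L}$. In curvature at most $-1$, the function $y(r)=\sinh d_0(\mathbf c(r),\mathbf c')$ satisfies $y''\ge y$. Together with \eqref{good}, this shows that for a suitable origin on $\mathbf c'$ and some $c_\vv>0$,
\begin{equation}\label{close}
d_0(\mathbf c(r),\mathbf c'(r))=O(e^{-c_\vv L})\quad\text{for }|r-\sigma|\le(\tfrac12-\tfrac34\vv)\ell L .
\end{equation}
For $s\in I_L$ we then have $|b'(\tg_s)-b(\tg_s)|\le d_0(\tg_s,\mathbf c'(b(\tg_s)))=O(L^{1/4})$. As $G_0$ is bounded,
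\begin{equation}\label{sigclose}
|\sigma-\sigma'|=O(L^{1/4}).
\end{equation}

\subsection{Convergence of the Dirichlet forms}

We use the convergence of Hilbert spaces of Kuwae and Shioya \cite{KS}, through the maps $\Phi\mapsto\Phi(Y^L)$ defined on bounded continuous $\Phi\in\Hc_0$. Thus $H_L\in L^2(\mu_L)$ converges \emph{weakly} to $H\in\Hc_0$ if it is bounded and $\EE[H_L\Phi(Y^L)]\to(H,\Phi)$ for all such $\Phi$. It converges \emph{strongly} if the norms converge as well.

Weak convergence implies
\begin{equation}\label{weak}
\EE[H_L\Psi(Y^L)]\to(H,\Psi)\qquad\text{for all }\Psi\in\Sc .
\end{equation}
Indeed, by \eqref{quasi} and mixing, this holds when $\Psi$ is a product of three bounded Lipschitz functions of finitely many increments lying in $(-\infty,0)$, $[0,1]$ and $(1,\infty)$ respectively. Such products span a dense subspace of $\Hc$.

Forms are Mosco convergent if they satisfy the lower limit inequality along weakly convergent sequences, and every element of the limiting domain is a strong limit along which the energies converge. By \cite[Theorem 2.4]{KS}, this implies that the semigroups map strongly convergent sequences to strongly convergent sequences with the corresponding limits.

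\medskip
\noindent\textbf{Proof of Theorem \ref{T2}.} We show that $L^3\E_L$ Mosco converges to
$$\E_\infty(\Phi,\Phi)=\tfrac\chi2|\partial\Phi|^2,\qquad\D(\E_\infty)=\D(\partial)\cap\Hc_0 .$$

\textbf{(a) The limiting form.} Let $f$ be the kernel of an element of the $n$-th Wiener chaos of $\Hc_0$, extended by zero outside $[0,1]^n$, and let $\mathbf 1=(1,\dots,1)$. The transition operator of the reptation process applies $U_{B_t}$, projects onto the increments in $J_t$, and averages over $B$. It therefore acts by
\begin{equation}\label{chaos}
T_tf(x)=\EE\big[f(x-B_t\mathbf 1);\ x-B_s\mathbf 1\in[0,1]^n\text{ for all }s\le t\big].
\end{equation}
This is the Dirichlet heat semigroup on each segment of the cube parallel to $\mathbf 1$. Its form domain consists of the $f$ whose extension by zero has a square integrable derivative in the direction $\mathbf 1$. So its form is $\E_\infty$.

Let $\Sc_0$ consist of the $\Phi\in\Sc$ that depend only on the increments in some compact subinterval of $(0,1)$. It is a core for $\E_\infty$. To see this, truncate the chaos expansion, contract the kernels towards the centre of the cube, and mollify with $\int\zeta(a)U_a\dd a$. The last operator is bounded from $\Hc$ to $\D(\partial)$, so the function to which it is applied may be replaced by a bounded Lipschitz cylinder function.

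\textbf{(b) Recovery sequences.} Let $\Phi\in\Sc_0$, and take $\vv$ so small that $\Phi$ depends only on the increments in $[\vv,1-\vv]$. At fixed $\xi$, the function $\hat\Phi$ is $O(L^{-1})$-Lipschitz in $\sigma$. By \eqref{close} and Stokes' theorem, replacing $\mathbf c$ by $\mathbf c'$ changes it by an exponentially small amount. So \eqref{sigclose} gives $v(\hat\Phi)=O(L^{-3/2})$.

Let $F_L$ be the function given by Lemma \ref{Lproj} for $G=\hat\Phi$. It belongs to $\D(\E_L)$ by Lemma \ref{Ldom}. By \eqref{qv}, \eqref{hatY} and \eqref{chain}, $F_L\to\Phi$ strongly and
\begin{equation}\label{limsup}
\limsup_{L\to\infty}L^3\E_L(F_L,F_L)\le\frac{\kappa_\vv}{2\ell^2}|\partial\Phi|^2 .
\end{equation}
Letting $\vv\to0$ and using (a), a diagonal argument gives, for each $\Phi\in\D(\partial)\cap\Hc_0$, a strongly convergent sequence with $\limsup L^3\E_L\le\frac\chi2|\partial\Phi|^2$.

\textbf{(c) Positivity of the mobility.} For nonconstant $\Phi\in\Sc_0$, Theorem \ref{T1} and \eqref{limsup} give $\Var(\Phi)\le C\chi|\partial\Phi|^2$. Hence $\chi>0$.

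\textbf{(d) The lower limit.} Let $H_L\to H$ weakly, with $A_0=\liminf L^{3/2}\|DH_L\|_2<\infty$. By density and passage to a subsequence, we may assume that $H_L\in\F C_b^1\subset\T_L$ and that the lower limit is a limit. For $\Psi\in\Sc$, Cauchy--Schwarz, \eqref{qv} and \eqref{hatY} give
$$\limsup_{L\to\infty}L^2\big|\EE[\hat\Psi\langle D\sigma,DH_L\rangle]\big|\le\kappa_\vv^{1/2}|\Psi|A_0 .$$
Apply Lemma \ref{Ldivcurl} and \eqref{weak}, and let $\vv\to0$. We obtain
$$\frac\kappa\ell\,|(H,\partial\Psi)|\le\kappa^{1/2}|\Psi|A_0 .$$
Since $\Sc$ is a core for the skew-adjoint operator $\partial$ and $\kappa>0$, it follows that $H\in\D(\partial)$ and $\chi|\partial H|^2\le A_0^2$.

This proves Mosco convergence, and hence convergence of the semigroups. Multiplication by $\Phi(Y^L)$, for bounded continuous $\Phi$, also preserves strong convergence. The Markov property now gives convergence of the finite-dimensional distributions. \hfill$\square$

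\medskip
\noindent\textbf{Proof of Theorem \ref{T3}.}
\textbf{(i)} The lower bound is Theorem \ref{T1}. For the upper bound take a real nondegenerate $\omega$, and use a recovery sequence for $\Phi=\int_0^1\sin(\pi x)\dd Y(x)$, which satisfies $|\partial\Phi|^2=\pi^2\Var(\Phi)$.

\textbf{(ii) Upper bound.} Fix $\varphi\in C_c^\infty((0,1))$ with $\int\varphi=1$, and take $\vv$ so small that its support lies in $(\vv,1-\vv)$. Put
$$Z_\varphi=\int\varphi(x)h(\tg_{xL})\dd x,\qquad\hat Z=\int\varphi(x)\,h\Big(\mathbf c\big(\sigma+(x-\tfrac12)\ell L\big)\Big)\dd x .$$
By Lemma \ref{Ldom}, $Z-Z_\varphi\in\D(\E_L)$. Moreover
\begin{equation}\label{DZ}
D\hat Z=\ell^{-1}L^{-1/2}\Big(\int\varphi\dd\hat Y^L\Big)D\sigma .
\end{equation}
Let $K\in\T_L$ be a smooth $1$-Lipschitz truncation of $\hat Z-Z_\varphi$ at height $L$. On $\G_L$ we have $|\hat Z-Z_\varphi|\le C\sqrt L(1+\sup_{[0,1]}|\hat Y^L|)$. So the truncation is active with probability $O(L^{-p})$ for every $p$, and $\|D(Z_\varphi+K)-D\hat Z\|_2=O(L^{-p})$.

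By \eqref{DZ}, near $\sigma$ the derivative of $\hat Z$ in $\sigma$ is $O(L^{-1/2})\sup_{[0,1]}|\hat Y^L|$. Thus \eqref{close} and \eqref{sigclose} give $v(K)=O(L^{-1/2})$. Let $F$ be given by Lemma \ref{Lproj} for $G=K$, and take $\mathbf V=DZ_\varphi$. By \eqref{qv} and \eqref{hatY},
\begin{equation}\label{Dup}
L^2\mathbf D(L)\le L^2\|D(Z_\varphi+F)\|_2^2\le\kappa_\vv\ell^{-2}\,\Sigma\int\varphi^2+o(1).
\end{equation}
Let $\vv\to0$ and then $\int\varphi^2\to1$. This gives $\limsup L^2\mathbf D(L)\le\chi\Sigma$.

\textbf{Lower bound.} Keep $\varphi$ fixed. Choose $F_L\in\F C_b^1$ with $\|D(Z+F_L)\|_2^2\le\mathbf D(L)+L^{-3}$, and put
$$H_L=L^{-1/2}(Z+F_L-Z_\varphi-F),\qquad K_L=L^{-1/2}(Z+F_L-Z_\varphi-K).$$
Adding a constant to $F_L$, we may centre $H_L$. By \eqref{Dup} and Theorem \ref{T1}, $\|H_L\|_2+L^{3/2}\|DH_L\|_2\le C+o(1)$. The same bound holds for $K_L\in\T_L$, and $\|K_L-H_L\|_2\to0$.

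Pass to a subsequence along which $L^2\mathbf D(L)$ tends to its lower limit $\mathbf D_*$ and $H_L$ converges weakly to some $H\in\Hc_0$. Then $|H|\le C$. For $\Psi\in\Sc$, \eqref{DZ} and Lemma \ref{Ldivcurl} show that, up to an error $C\vv^{1/4}+o(1)$,
$$L^{3/2}\,\EE\big[\hat\Psi\langle D\sigma,D(Z+F_L)\rangle\big]=\frac{\kappa_\vv}\ell\Big[\Big(\Psi,\int\varphi\dd Y\Big)-(\partial\Psi,H)\Big].$$
The left side is at most $\kappa_\vv^{1/2}|\Psi|\mathbf D_*^{1/2}+o(1)$. Let $\Pi_0$ be the projection onto $\Hc_0$. Letting $\vv\to0$, we get
$$\chi^{1/2}\Big[\Big(\Psi,\int\varphi\dd Y\Big)-C|\Pi_0\partial\Psi|\Big]\le|\Psi|\,\mathbf D_*^{1/2},$$
where $C$ does not depend on $\Psi$. The inequality extends to $\Psi\in\D(\partial)$. Take $\Psi=\int\zeta\dd Y$ with $\zeta\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$. Then $\Pi_0\partial\Psi=0$, the inner product equals $\Sigma$, and $|\Psi|^2=\Sigma\int\zeta^2$. Letting $\int\zeta^2\to1$ gives $\mathbf D_*\ge\chi\Sigma$.

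\textbf{(iii)} Let $\tilde o$ be a lift of $o$. Let $u$ be a smooth function on $\tM$ that, outside the unit ball around $\tilde o$, depends only on the direction from $\tilde o$. Rauch's comparison theorem gives $|\nabla u|\le Ce^{-d_0(\tilde o,\cdot)}$. By Lemma \ref{Lhyp} the law of $\tg_\infty$ has no atoms, so we can choose $u$ with $\Var\,u(\tg_\infty)>0$. The function $F=\int_{L-1}^Lu(\tg_s)\dd s$ lies in the pinned domain by Lemma \ref{Ldom}. Its variance tends to $\Var\,u(\tg_\infty)$, while its energy is at most $Ce^{-cL}$ by Lemma \ref{Lhyp}. \hfill$\square$

\appendix
\section{Appendix}

\noindent\textbf{Proof of Lemma \ref{Ldom}.} By truncation we may assume that $F$ is bounded. Let $\delta=L/n$. For $f\in C^1(M^n)$, the function
$$A_f(\gamma)=\frac1\delta\int_0^\delta f(\gamma_a,\gamma_{a+\delta},\dots,\gamma_{a+(n-1)\delta})\dd a$$
belongs to $\D(\E_L)$, with $DA_f(a+j\delta)=\delta^{-1}\nabla_jf$. Indeed, by density in $C^1$ it suffices to consider products $f=\prod_jf_j(x_j)$. Cut $[0,\delta]$ into small pieces, and replace each $f_j(\gamma_{a+j\delta})$ by its average over the piece containing $a$. The resulting functions lie in $\D(\E_L)$. They and their gradients converge boundedly as the pieces shrink.

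Let $\vartheta$ be a smooth cutoff on $M^2$, equal to $1$ near the diagonal and supported within half the injectivity radius of it. Take
$$f(x_0,\dots,x_{n-1})=F(\eta)\prod_j\vartheta(x_j,x_{j+1}),$$
where $\eta$ is the step path whose values on the cells $[j\delta,(j+1)\delta)$ are the successive nearest lifts of the $x_j$. By invariance, $f$ is well defined and $C^1$. In the pinned case add a factor $\vartheta(o,x_0)$, and lift $x_0$ near the fixed lift of $o$.

Outside an event of probability $O(ne^{-cn})$, with $L$ fixed, $\gamma$ oscillates so little on intervals of length $2\delta$ that the cutoffs are inactive and the step paths $\eta^a$ discretise $\tg$. On the exceptional event, $\|DA_f\|$ is at most polynomial in $n$. Off it, $DA_f(a+j\delta)$ is the mean of $DF(\eta^a)$ over the $j$-th cell, and $\|DA_f\|\le\sup\|DF\|$ by Jensen's inequality. As $n\to\infty$, $\eta^a\to\tg$ uniformly, and so $DF(\eta^a)\to DF(\tg)$ in $L^2([0,L])$, uniformly in $a$. Hence $A_f\to F$ and $DA_f\to DF$ in mean square. The form is closed, and the lemma follows. \hfill$\square$

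\medskip
\noindent\textbf{Proof of Lemma \ref{Lhyp}.} By McKean's inequality, the Laplacian of $g_0$ on $\tM$ has spectrum bounded away from zero. The metrics are bi-Lipschitz, so the same holds for $g$. The heat kernel of $\tM$ is therefore at most $Ce^{-ct}$ for $t\ge1$. Balls grow at most exponentially, which gives the first estimate. Let $c_1$ denote its constant $c$.

The diameters $D_j$ of $\tg([j,j+1])$ have uniformly Gaussian tails, conditionally on the past. Outside an event of probability $Ce^{-cn}$, we thus have $d_0(x,\tg_j)\ge c_1j$ and $D_j\le c_1j/2$ for all $j\ge n$. Then $(\tg_j|\tg_t)_x\ge c_1j/2$ for $t\in[j,j+1]$. In a Gromov hyperbolic space there is $a>0$ with
$$e^{-a(y_0|y_i)_x}\le C\sum_{j=1}^ie^{-a(y_{j-1}|y_j)_x}$$
for every finite sequence of points \cite[III.H.3]{BH}. Hence $(\tg_n|\tg_t)_x\ge c_1n/2-C$ for all $t\ge n$, and $\tg_t$ converges to the boundary.

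Let $r$ be large and $n=\lceil4r/c_1\rceil$. We discard events of probability $Ce^{-cr}$ without further mention. Suppose that $(z|\tg_t)_x\ge r$. Then $(z|\tg_{t\wedge n})_x\ge r-C$. So the geodesic $[x,\tg_{t\wedge n}]$ passes within distance $C$ of the deterministic point $y\in[x,z]$ with $d_0(x,y)=r$. By thinness of triangles, this geodesic lies within $C\log n$ of the polygon through the points $\tg_j$, $j\le t\wedge n$, and $\tg_{t\wedge n}$.

Fix a small $\alpha>0$. We may assume that $D_j\le\alpha r$ for all $j\le n$, so that $d_0(\tg_j,y)\le2\alpha r$ for some $j\le n$. We may also assume that $d_0(x,\tg_s)<r/2$ for $s\le c_2r$, with a suitable $c_2>0$. Then $j>c_2r$. If $2\alpha<c_1c_2$, the first estimate bounds the probability of this by $\sum_{j>c_2r}Ce^{-cj}\le Ce^{-cr}$. \hfill$\square$

\end{document}
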